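\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\mathrm{Rm}}

\begin{document}
\title{Stable singularity formation in polarized axial symmetry:\\
the exact range of Kasner exponents.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

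\begin{abstract}
Alexakis and Fournodavlos proved that the Schwarzschild singularity is stable under
polarized axi-symmetric vacuum perturbations. We remove the assumption of closeness to
Schwarzschild. Contracting polarized data form a Kasner-like singularity wherever they
vary slowly on the scale set by their mean curvature and the exponent $p_\phi$ of the
rotation direction stays away from zero. The criterion is local and holds on the axis.
Its range is exact: in a spatially closed space-time, a Kasner-like singularity with
$p_\phi\not\equiv0$ is stable, with power-law remainders, if and only if $p_\phi$ has no
zeros. If $p_\phi$ changes sign, generic nearby solutions have no such asymptotics. For
Schwarzschild, smallness of the perturbation in uniformly local $H^6\times H^5$ suffices.
\end{abstract}

\section{Introduction}

The main theorem of \cite{AF} concerns small polarized axi-symmetric perturbations of
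the Schwarzschild data on a hypersurface $\{r=r_0\}$ close to the singularity. Their
vacuum developments end at a space-like singularity. At each of its points the metric
approaches a Kasner metric, with relative error $O(r^{1/4})$ and with exponents near
$(-\frac13,\frac23,\frac23)$. We ask how far from Schwarzschild such a theorem remains
true. The answer depends on a single function on the singularity, the Kasner exponent
$p_\phi$ of the rotation direction.

\subsection{The results.}

Call a singularity \emph{Kasner-like} if $tk$ converges to a matrix of Kasner exponents
with an error $O(t^\sigma)$ for some $\sigma>0$. Here $t$ is the proper time remaining
until the singularity and $k$ is the second fundamental form of its level sets. A rough
statement follows; the precise ones are in Section \ref{s:precise}.

\begin{theorem}\label{t:rough}
The following hold for the Einstein vacuum equations in polarized axial symmetry.
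\begin{enumerate}
\item[(i)] Suppose that near a point the data are contracting and vary slowly on the
length scale $1/\tr k$, and that the eigenvalue of $k/\tr k$ in the rotation direction is
bounded away from zero. Then every observer through that point ends at a Kasner-like
singularity. The point may lie on the axis, and nothing is assumed elsewhere.
\item[(ii)] In a spatially closed space-time, a Kasner-like singularity with
$p_\phi\not\equiv0$ is stable if and only if $p_\phi$ vanishes nowhere.
\item[(iii)] If $p_\phi$ changes sign, then only a meagre set of nearby data lead to an
everywhere Kasner-like singularity. This happens on $\Sp^2\times\Sp^1$ for solutions
that equal Schwarzschild near both axes.
\end{enumerate}
\end{theorem}

Thus the conclusion of \cite{AF} extends to the whole range $p_\phi\neq0$, and it does
not extend to all large data, even generically.

\begin{remark}
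Near Schwarzschild we obtain Theorem \ref{t:schw}. It requires smallness of $6$
derivatives of the metric, against more than $163$ in \cite{AF}. The initial radius is
any $r_0\in(0,2M)$, the perturbation need not decay along the cylinder, and the relative
error is $O(r^{1-\eta})$ for any prescribed $\eta>0$. We take the data to be smooth, and
we do not pursue the finer bound on the off-diagonal coefficient in the appendix of
\cite{AF}.
\end{remark}

\subsection{Earlier work on black hole and Big Bang singularities.}

Isenberg and Moncrief established velocity dominated behaviour for polarized Gowdy
space-times \cite{IM90}, and later constructed analytic examples with one Killing field
\cite{IM02}. Fournodavlos, Rodnianski and Speck \cite{FRS} proved that every singular
Kasner solution on $\mathbb T^3$ is stable under polarized $U(1)$ perturbations. Dong
\cite{D} gave another proof, and Urban \cite{U} treated certain homogeneous backgrounds
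over other closed surfaces. These three results have no axis and assume closeness to a
homogeneous solution. Without symmetry, Kasner is linearly unstable \cite{P}.

Formation criteria that mention no background are due to Oude Groeniger, Petersen and
Ringstr\"om \cite{OPR}, with complete asymptotics in \cite{FR}. Beyer and Oliynyk
\cite{BO} introduced localized stability results. The closest relative of part (i) is
the localized criterion of Franco-Grisales \cite{F} for the Einstein--scalar field
system. These works require sub-critical exponents, which do not exist in $3+1$ vacuum.
Moreover \cite{F} requires distinct exponents, which is impossible on an axis.

\subsubsection*{Outlook.}
Berger and Moncrief \cite{BM} gave numerical support to the conjecture that polarized
$U(1)$ singularities are velocity dominated. Part (iii) disproves this in the strong
form in which the remainders are $O(t^\sigma)$, as they are in \cite{AF}. It does not
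exclude convergence without a power rate near the zeros of $p_\phi$. We leave that
question open.

\subsection{An outline of the proof.}

We do not pass to the quotient near the axis. We use harmonic time, as in
\cite{CR,BO,D}, and a symmetric hyperbolic frame system of the kind found in
\cite{BB,F}. From \cite{FRS} we take the Fermi frame, the observation that polarization
removes the unstable connection coefficients, and the interpolation between decaying
low norms and growing high norms. The symmetry is used only pointwise, through the
reflection that fixes a given world line. It is never differentiated, so the axis causes
no singular terms. We then recover a geodesic gauge by solving the eikonal equation
backwards from the singularity.

For the converse, let $p_1$ be the larger exponent orthogonal to the rotation. It tends
to $1$ where $p_\phi\to0$. The rate of convergence at a point is no better than
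$t^{2(1-p_1)}$, unless the exponents are stationary along the $p_1$-direction. Hence a
uniform rate forces a degeneracy on an open set where $p_\phi\neq0$. There part (i)
applies, and we use it to destroy the degeneracy by small perturbations of the data.

\section{The precise formulation of the results.}\label{s:precise}

Initial data $(\Sigma,g,k)$ are smooth, connected and three-dimensional, and they solve
the vacuum constraints. Their maximal globally hyperbolic development is $(\M,\g)$. The
sign of $k$ is such that $H=\tr k>0$ means contraction towards the future.

We call the data \emph{polarized} if they are invariant under an effective action of
$O(2)$ with the following property. Every point is fixed by an element of
$O(2)\setminus SO(2)$ whose differential there is a reflection in a plane. The model is
$\phi\mapsto\phi_0\pm\phi$ on $\Sp^2\times\R$, which gives the class in \cite{AF}. Let
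$Z=\p_\phi$ generate the rotations, and let $\zeta$ be a unit normal of the plane. Then
$\zeta$ is an eigenvector of $k$. Off the axis $\{Z=0\}$ it equals $\pm Z/|Z|$, and on
the axis its eigenvalue is at least double. The fixed surfaces of the reflections are
called \emph{meridian surfaces}. The action extends isometrically to $\M$.

\begin{definition}\label{d:patch}
A \emph{Kasner-like patch of order $\sigma>0$} is an invariant open subset
$((0,T)\times V,-dt^2+g_t)$ of $\M$ such that:
\begin{itemize}
\item $t$ is the supremum of the lengths of the future causal curves in $\M$ from the
given point;
\item in orthonormal frames parallel along the $t$-lines, $tk=P+O(t^\sigma)$, where $P$ is
smooth on $V$ and $\tr P=\tr P^2=1$.
\end{itemize}
Here $O(\cdot)$ bounds also hold for every derivative along $V$, locally uniformly. We
say that $\M$ \emph{has a Kasner-like singularity} if the whole future of some Cauchy
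hypersurface is such a patch.
\end{definition}

The function $t$ is the cosmological time of \cite{AGH}, with reversed orientation.
Since it is intrinsic, two patches have the same $t$-lines and exponents where they
overlap. We write $p_\phi=P(\zeta,\zeta)$, and $p_1\ge p_2$ for the other eigenvalues.
The Kasner relations give
\begin{equation}\label{e:alg}
(1-p_1)(1-p_2)=p_\phi^2,\qquad\text{hence}\qquad
\tfrac34p_\phi^2\le 1-p_1\le|p_\phi|.
\end{equation}

\begin{theorem}\label{t:form}
For every $\delta\in(0,1]$ there are $s\in\mathbb N$ and $\e,\sigma>0$ with the
following property. Let $x_0$ be a point of a polarized data set with $H_0=H(x_0)>0$.
Suppose that the ball $B$ of radius $1/(\e H_0)$ about $x_0$ is relatively compact and
that
\begin{equation}\label{e:hyp}
|k(\zeta,\zeta)|(x_0)\ge\delta H_0,\qquad
\sup_B\big(|\nabla^j\Rm(g)|+|\nabla^{j+1}k|\big)\le\e H_0^{j+2}\quad(0\le j\le s).
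\end{equation}
Then $\M$ contains a Kasner-like patch of order $\sigma$ in which every
future-inextendible causal curve from $x_0$ ends, with $t\to0$. Its exponents are within
$\delta/2$ of the corresponding eigenvalues of $k/H$ at $x_0$, and
\begin{equation}\label{e:kre}
t^4\,\mathbf R_{\alpha\beta\gamma\delta}\mathbf R^{\alpha\beta\gamma\delta}
\longrightarrow16\,p_\phi^2(1-p_\phi).
\end{equation}
If $\Sigma$ is closed and \eqref{e:hyp} holds at every point, then $\M$ has a
Kasner-like singularity of order $\sigma$.
\end{theorem}

No injectivity radius bound is needed. The flat value $p_\phi=1$ is allowed; at all other
admissible values the curvature blows up.

In the next theorem $\Sigma=\Sp^2\times\R_z$, and the norm of $H^l_{\rm ul}$ is the
supremum of the $H^l$ norms over unit intervals in $z$.

\begin{theorem}\label{t:schw}
Let $0<r_0<2M$ and $0<\eta<\frac23$. Consider polarized data with bounded derivatives of
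every order, sufficiently close in $H^6_{\rm ul}\times H^5_{\rm ul}$ to the Schwarzschild
data on $\{r=r_0\}$. Then $\M$ has a Kasner-like singularity of order
$\sigma=\frac23-\eta$, and \eqref{e:kre} holds. In suitable coordinates
$(t,\theta,y,\phi)$,
\[
\g=-dt^2+\sum_{A,B=1}^2\big(\delta_{AB}+O(t^\sigma)\big)t^{p_A+p_B}\omega^A\omega^B
+\big(1+O(t^\sigma)\big)t^{2p_\phi}a^2\sin^2\theta\,d\phi^2 ,
\]
with $\omega^1=a_1d\theta$ and $\omega^2=a_2dy$. The $t$-independent quantities
$p_1,p_2,p_\phi,\omega^1,\omega^2,a$ are smooth and uniformly within $\eta$ of their
Schwarzschild values.
\end{theorem}

Finally, fix a closed $\Sigma$ with an action as above. Let $\X$ be the space of
polarized data with the $C^\infty$ topology, which is a Baire space. Let
$\KK_\sigma\subset\X$ consist of the data that lead to a Kasner-like singularity of order
$\sigma$, and let $\KK=\bigcup_{\sigma>0}\KK_\sigma$. We call $\dd\in\KK$ \emph{stable} if it
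is an interior point of some $\KK_\sigma$.

\begin{theorem}\label{t:iff}
\begin{enumerate}
\item[(a)] A datum in $\KK$ with $p_\phi\not\equiv0$ is stable if and only if $p_\phi$
vanishes nowhere.
\item[(b)] The data in $\KK$ for which $p_\phi$ vanishes somewhere, but not identically,
form a meagre subset of $\X$.
\item[(c)] If $p_\phi$ changes sign for $\dd\in\KK$, then $\KK$ is meagre in a
neighbourhood of $\dd$. Such data exist on $\Sp^2\times\Sp^1$, with developments that
equal Schwarzschild near both axes close to the singularity.
\end{enumerate}
\end{theorem}

We use Cauchy stability without further comment. It respects the symmetry, as one sees
in the wave map gauge relative to the unperturbed solution.

\section{The reduced equations in harmonic time.}

Let $\Box_\g\tau=0$, with $\tau=0$ on $\Sigma$ and a prescribed positive invariant
initial lapse. Write $\g=-N^2d\tau^2+g_\tau$, and propagate a local orthonormal frame by
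$\p_\tau e_I=Nk_{IJ}e_J$. Repeated indices are summed. Set
\begin{gather*}
E_I=Ne_I,\qquad K_{IJ}=Nk_{IJ},\qquad h=\tr K,\qquad Q=h\,\mathrm{Id}-K,\\
\Gamma_{IJB}=Ng_\tau(\nabla_{e_I}e_J,e_B),\qquad a_I=E_I\log N,\qquad
b_J=a_J+\Gamma_{CJC},
\end{gather*}
and $D_IK_{JB}=E_IK_{JB}-\Gamma_{IJC}K_{CB}-\Gamma_{IBC}K_{JC}$. The gauge condition
reads $\p_\tau\log N=-h$. Together with the variation formula for the Levi-Civita
connection, it gives
\begin{equation}\label{e:kin}
\p_\tau E_I=-Q_{IJ}E_J,\qquad
\p_\tau\Gamma_{IJB}=-Q_{IC}\Gamma_{CJB}+D_BK_{IJ}-D_JK_{IB},
\end{equation}
and $\p_\tau a_J=-Q_{JC}a_C-E_Jh$. The momentum constraint is
$E_Jh=D_CK_{CJ}+Q_{JC}a_C$, and the evolution equation for $k$ is
$\p_\tau K=N^2\mathrm{Ric}-N\nabla^2N$. Writing $w=(\Gamma,b)$, we find
\begin{align*}
\p_\tau K_{IJ}&=E_C\Gamma_{(IJ)C}-E_{(I}b_{J)}+(w*w)_{IJ},\\
\p_\tau b_J&=-D_CK_{CJ}-3Q_{JC}a_C-Q_{CI}\Gamma_{IJC},
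\end{align*}
where $w*w$ is quadratic with constant coefficients. Put
$|w|^2=\frac12\Gamma_{IJB}\Gamma_{IJB}+b_Jb_J$. In $\frac12\p_\tau(|K|^2+|w|^2)$ the
terms with derivatives add up to $E_C(K_{IJ}\Gamma_{IJC}-K_{CJ}b_J)$. We therefore have
a symmetric hyperbolic system
\begin{equation}\label{e:sys}
\p_\tau E=-QE,\qquad \p_\tau K=\mathcal A_IE_Iw+w*w,\qquad
\p_\tau w=\mathcal A_I^{T}E_IK+L(K)w,
\end{equation}
with constant $\mathcal A_I$ and with $L$ linear in $K$. It is equivariant under $O(3)$
acting on the frame indices.

\subsection{The undifferentiated terms.}

Let $K=\mathrm{diag}(\kappa_1,\kappa_2,\kappa_3)$ and $q_I=h-\kappa_I$. We suspend the
summation convention in this subsection. For fixed $J$, put $\gamma_C=\Gamma_{CJC}$ for
$C\ne J$. Put also $(n_1,n_2,n_3)=(\Gamma_{123},\Gamma_{231},\Gamma_{312})$. The
corresponding components of $L(K)w$ are
\begin{gather}
\gamma_C:\ -q_J\gamma_C,\qquad\quad
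b_J:\ -3q_Jb_J+\sum_{C\ne J}(4q_J-2q_C)\gamma_C,\label{e:block}\\
n_1:\ -q_1n_1+(\kappa_1-\kappa_3)n_2+(\kappa_1-\kappa_2)n_3,
\quad\text{and cyclically}.\notag
\end{gather}
For $K=\mathrm{diag}(-\frac13,\frac23,\frac23)$, the form
$|w|^2-\langle L(K)w,w\rangle$ splits into blocks of the three types
\begin{gather*}
5b^2+\tfrac73(\gamma^2+\gamma'^2)-\tfrac{14}3b(\gamma+\gamma'),\qquad
2b^2+\tfrac43(\gamma^2+\gamma'^2)+b(\tfrac43\gamma-\tfrac23\gamma'),\\
\tfrac73n_1^2+\tfrac13(n_2^2+n_3^2)+(n_2-n_3)^2+n_1(n_2+n_3).
\end{gather*}
Completing squares shows that each is non-negative. Thus
\begin{equation}\label{e:schwL}
\langle L(K)w,w\rangle\le|w|^2\quad\text{and}\quad Q\ge\tfrac13
\qquad\text{for the Schwarzschild exponents.}
\end{equation}

\subsection{The reflections.}

Let $R_\zeta$ denote the action on frame indices of the reflection in $\zeta^\perp$.

\begin{lemma}\label{l:refl}
For a polarized solution, at each $x$ there is a unit vector $\zeta(x)\in\R^3$,
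independent of $\tau$, with
\begin{equation}\label{e:R}
R_\zeta K=K,\qquad |w-R_\zeta w|\le C_0|E|.
\end{equation}
Here $|E|$ is the norm of the coordinate components $E_I^i$, and $C_0$ depends only on a
bound for the connection form $\mathring\omega_{iJB}$ of the initial frame.
\end{lemma}

\begin{proof}
The transport of the frame defines bundle isometries $(T\Sigma,g_0)\to(T\Sigma,g_\tau)$
that commute with $O(2)$. Hence the reflection fixing $x$ acts on the frame at $x$ by a
matrix independent of $\tau$. The arrays $K$, $a$ and
$\Gamma_{IJB}-E_I^i\mathring\omega_{iJB}$ are the components of invariant tensors; the
last is a difference of two invariant connections, evaluated on $E_I$. So they are fixed
by $R_\zeta$.
\end{proof}

\section{The estimates for the reduced system.}

We consider \eqref{e:sys} for $x\in\R^n$, with $E_I=E_I^i\p_i$ and any $n\ge2$. There are
two cases.
\begin{itemize}
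\item[(A)] $\zeta(x)$ is arbitrary. We put $\mathcal V=\R^3$.
\item[(B)] $\zeta\equiv(0,0,1)$ and $E_3\equiv0$. We put $\mathcal V=\zeta^\perp$.
\end{itemize}
Case (B) describes a solution off the axis in a rotation invariant frame with
$e_3=\zeta$, using coordinates on a meridian surface. There $E_3$ annihilates all the
unknowns and can be dropped. Balls about the origin of $\R^n$ are denoted by $B_R$.

\begin{proposition}\label{p:main}
Fix $C_0$, $A_0\ge\mu>\nu>0$ and an integer $m>\frac n2+A_0/\mu$. Put
$R(\tau)=1+e^{-\mu\tau/4}$. Consider a smooth solution of \eqref{e:sys} and \eqref{e:R}
on $\{0\le\tau<T,\ |x|\le R(\tau)\}$ whose data on $B_2$ satisfy
\[
\|K\|_{H^m}\le C_0,\quad \|E\|_{H^m}+\|w\|_{H^m}\le\epsilon,\quad
Q|_{\mathcal V}\ge\mu,\quad \langle L(K)\,\cdot,\cdot\rangle\le A_0|\cdot|^2 .
\]
If $\epsilon$ is small in terms of the fixed constants, then
\begin{equation}\label{e:low}
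|E|\le C\epsilon e^{-\mu\tau/2},\qquad |\p_\tau K|\le C\epsilon e^{-c\tau},
\end{equation}
with $C,c>0$ depending only on those constants. Moreover, for every $j$,
\begin{equation}\label{e:all}
\|E\|_{C^j}+\|w\|_{C^j}\le C_je^{-\nu\tau},\qquad
\|\p_\tau K\|_{C^j}\le C_je^{-2\nu\tau}.
\end{equation}
Each $C_j$ depends in addition on finitely many derivatives of the data, but not on $T$.
\end{proposition}

\begin{proof}
Let $\vartheta=1/(m-\frac n2)<\mu/A_0\le1$. Choose $A>A_1>A_0$ and
$\max\{\nu,\mu/2\}<\nu_1<\mu$ such that $c:=\nu_1-\vartheta A>0$. Put $U=(K,w)$,
$X_l=\|U\|_{H^l}$ and $W_l=e^{\nu_1\tau}\|E\|_{H^l}$, with norms over $B_{R(\tau)}$. We
make the bootstrap assumptions
\begin{equation}\label{e:boot}
|K-K(0,\cdot)|\le\epsilon^{1/2},\qquad X_m\le(C_0+1)e^{A\tau}.
\end{equation}
Then $Q|_{\mathcal V}\ge\nu_1$ and $\langle L(K)\,\cdot,\cdot\rangle\le A_1|\cdot|^2$. In
particular $|E|\le C\epsilon e^{-\nu_1\tau}$. We shall use the Gagliardo--Nirenberg
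inequality
\begin{equation}\label{e:GN}
\|\p f\|_{L^\infty}\le C\|f\|_{L^\infty}^{1-\vartheta}\|f\|_{H^m}^\vartheta .
\end{equation}

\emph{The lowest order.} Fix $x$ and let $\Pi=\frac12(1+R_\zeta)$. This projection is
independent of $\tau$ and commutes with $L(K)$. In an eigenbasis of $K$ with third vector
$\zeta$, its range consists of the blocks \eqref{e:block} with $J=1,2$. For these
$q_J\ge\nu_1$. Hence
\begin{equation}\label{e:ode}
\p_\tau|\Pi\Gamma|\le-\nu_1|\Pi\Gamma|+C|E||\p K|,\qquad
\p_\tau|\Pi b|\le-3\nu_1|\Pi b|+C|\Pi\Gamma|+C|E||\p K|.
\end{equation}
By \eqref{e:GN}, $|E||\p K|\le C\epsilon e^{-c\tau}$. With \eqref{e:R} this gives
$|w|\le C\epsilon e^{-c\tau}$. Thus $|\p U|\le Ce^{\vartheta A\tau}$, and the equation for
$K$ gives \eqref{e:low}. This improves the first assumption in \eqref{e:boot}.

\emph{The top order.} Let $1\le j\le i\le l$ and $\eta>0$. Since $K$ is bounded, the
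Gagliardo--Nirenberg and Young inequalities give
\[
\|\p^jK\,\p^{i-j}f\|_{L^2}
\le C\|f\|_{H^i}^{1-j/i}\big(\|f\|_{L^\infty}\|K\|_{H^i}\big)^{j/i}
\le\eta\|f\|_{H^l}+C_{l,\eta}\|f\|_{L^\infty}X_l .
\]
Commute \eqref{e:sys} with up to $l$ derivatives. Use this inequality for $QE$ and
$L(K)w$, and the Moser inequalities for $w*w$ and $[\p^i,E]\p U$. The lateral boundary
terms have a good sign, since $|E|\ll|R'|$. We obtain
\begin{align}
W_l'&\le\eta W_l+C_{l,\eta}\,\epsilon X_l,\label{e:W}\\
X_l'&\le\big(A_1+\eta+C_{l,\eta}(\|E\|_{C^1}+\|w\|_{L^\infty})\big)X_l
+C_le^{-c\tau}W_l.\label{e:X}
\end{align}
Fix $\eta=(A-A_1)/3$. For $l=m$, \eqref{e:W} gives $W_m\le C\epsilon e^{A\tau}$, and then
$\|E\|_{C^1}\le C\epsilon e^{-c\tau}$ by \eqref{e:GN}. Now \eqref{e:X} gives
$X_m\le(C_0+C\epsilon)e^{A\tau}$, which closes the bootstrap.

\emph{All orders.} For any $l$, add a small multiple of \eqref{e:W} to \eqref{e:X}. As
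$e^{-c\tau}$ is integrable, $X_l+W_l\le C_le^{A\tau}$, with the same $A$ for every $l$.
Interpolating with the $L^\infty$ bounds, we get, for all $j$ and all $\eta>0$,
\[
\|K\|_{C^j}\lesssim e^{\eta\tau},\qquad\|E\|_{C^j}\lesssim e^{-(\nu_1-\eta)\tau}.
\]
Then \eqref{e:ode} and \eqref{e:R} give $|w|\lesssim e^{-(\nu_1-\eta)\tau}$. One more
interpolation, and the equation for $K$, prove \eqref{e:all}.
\end{proof}

\begin{remark}\label{r:cont}
In case (B), $R_\zeta$-invariance of the data is preserved by uniqueness. So the
proposition gives global solutions of \eqref{e:sys} from such data, whether or not they
satisfy the constraints. Let $K_\infty=\lim K$. By \eqref{e:all} and continuous
dependence on bounded time intervals, $K_\infty$ and $e^{\nu\tau}(K-K_\infty)$ depend
continuously on the data, from $C^l(B_2)$ to $C^j(B_1)$ and uniformly in $\tau$, if $l$
is large in terms of $j$.
\end{remark}

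\section{The geodesic gauge and the asymptotics at the singularity.}\label{s:geo}

\subsection{Existence up to the singularity.}\label{s:exist}

We begin the proof of Theorem \ref{t:form}. Put $\mu=\delta^2/8$. Let $A_0\ge1$ bound
$L(K)$ for $|K|\le2$, take $m>\frac32+A_0/\mu$, and set $s=m+2$. Rescale so that
$H_0=\Lambda$ is large, and take $\e\le\Lambda^{-s-2}$. The derivatives of $\Rm$ and $k$
in \eqref{e:hyp} are then bounded by $1$ on the unit ball. Choose the initial lapse
$N=1/H$. The eigenvalues of $K=k/H$ are constant on this ball up to $O(\Lambda^{-1})$. By
the Hamiltonian constraint they satisfy the Kasner relations up to $O(\Lambda^{-2})$.

Suppose first that $K(\zeta,\zeta)\le\frac56$ at $x_0$. Then $Q\ge\mu$ by \eqref{e:alg}.
Pull the data back by $\exp_{x_0}$ to a ball of small universal radius, on which this map
is a local diffeomorphism, and use the radially parallel frame. We are in case (A).

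Otherwise $K(\zeta,\zeta)$ exceeds the other eigenvalues by at least $\frac14$, and
$Q\ge\mu$ on $\zeta^\perp$. The unit ball then misses the axis, and the eigenvector field
$\zeta$ has bounded covariant derivatives. Use normal coordinates and the radially
parallel frame on the meridian surface through $x_0$, which is totally geodesic, and put
$e_3=\zeta$. We are in case (B).

In both cases, after dilating the coordinate ball to $B_2$, the hypotheses of Proposition
\ref{p:main} hold with $\epsilon=O(\Lambda^{-1})$. Let $\Omega_\tau\subset\Sigma$ be the
union of the orbits that meet the image of $B_{R(\tau)}$. As long as the solution exists
in our gauge on $\{x\in\Omega_\tau\}$, it is invariant, so Lemma \ref{l:refl} and the
proposition apply to its pull-back. The boundary of $\Omega_\tau$ moves inwards faster
than light. On bounded time intervals, \eqref{e:all} controls $\g$, $\g^{-1}$ and all
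their derivatives. Local existence for the Einstein equations and for $\Box_\g\tau=0$
therefore continues the solution to all $\tau\ge0$. The resulting region is a development
of part of $\Sigma$, so it embeds in $\M$.

\subsection{The proper time to the singularity.}\label{s:time}

The rest of the argument uses only the conclusions of Proposition \ref{p:main} and
$h\ge\frac12$. Bounds $O(\cdot)$ include all $x$-derivatives, and we absorb powers of
$\tau$ by decreasing $\nu$ slightly.

The frame components of $N^2\Rm(g_\tau)$ and $N^2\nabla k$ tend to zero by \eqref{e:all}.
So the Hamiltonian constraint shows that $P=K_\infty/h_\infty$ satisfies the Kasner
relations, and $p_\phi\ne0$ by \eqref{e:alg}. By the Gauss--Codazzi equations and
Ricci flatness, the frame components of $(N/h)^2\Rm(\g)$ tend to those of the Kasner
metric with exponents $P$ at unit time. Its Kretschmann scalar is
$-16p_1p_2p_\phi=16p_\phi^2(1-p_\phi)$.

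By \eqref{e:low}, $x$ changes by $O(\epsilon)$ along a causal curve and converges as
$\tau\to\infty$. Such a curve has no future endpoint in $\M$. If $p_\phi\neq1$ at the
limit point, this is because the Kretschmann scalar diverges. If $p_\phi=1$, we are in
case (B), $|Z|\to0$, and at late times
\[
\mathbf D_\alpha Z_\beta\,\mathbf D^\alpha Z^\beta=2\g^{-1}(d|Z|,d|Z|)
=2|Z|^2N^{-2}\big(-K_{33}^2+\Gamma_{313}^2+\Gamma_{323}^2\big)<0 .
\]
An endpoint would be a zero of $Z$, since closed orbits cannot be null. At a zero, $Z$
generates a compact group of Lorentz transformations, hence rotations, and this scalar
is positive. That is a contradiction.

We now solve $\g^{-1}(dt,dt)=-1$ with $t=Nu$. The equation becomes
\[
\p_\tau u=hu-\sqrt{1+|\beta|^2},\qquad \beta_I=E_Iu+a_Iu .
\]
Extend $h,E,a$ from $B_{3/4}$ to $\R^n$, keeping their bounds. For $v=u-1/h$ we have
$\p_\tau v-hv=G(\tau,x,v,\p v)$. When $(v,\p v)$ is bounded, $G$ and all its derivatives
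in $(x,v,\p v)$ are $O(e^{-2\nu\tau})$.

Solve this backwards from $v=0$ at time $\tau_*$, by characteristics. As long as
$\|v\|_{C^2}\le1$, each $\p^jv$ obeys a transport equation that is damped backwards at
rate $h\ge\frac12$. Inductively in $j$, its source is at most
$C_je^{-2\nu\tau}(1+\|v\|_{C^j})$. Hence $\|v\|_{C^j}\le C_je^{-2\nu\tau}$, uniformly in
$\tau_*$. This improves the $C^2$ bound on $[\tau_0,\tau_*]$ for a fixed large $\tau_0$.
Letting $\tau_*\to\infty$ along a subsequence, we obtain a solution with
\[
u=1/h+O(e^{-2\nu\tau}),\qquad \beta,\ \p_\tau\beta=O(e^{-\nu\tau}).
\]

Along every future-inextendible causal curve that starts over $B_{1/2}$ with
$\tau\ge\tau_0$, the function $t$ decreases to $0$, at least as fast as proper time
elapses. Equality holds along its gradient lines. So $t$ is the supremum in Definition
\ref{d:patch}. In particular it descends from the chart to $\M$, it is invariant, and
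it does not depend on the chart.

With $e_0=N^{-1}\p_\tau$, the unit normal and an orthonormal frame of the level sets of
$t$ are
\[
\tilde e_0=\sqrt{1+|\beta|^2}\,e_0+\beta_Ie_I,\qquad
\tilde e_I=e_I+\frac{\beta_I(e_0+\tilde e_0)}{1+\sqrt{1+|\beta|^2}} .
\]
The connection of the old frame is given by $N\mathbf D_0e_0=a_Ie_I$,
$N\mathbf D_0e_I=a_Ie_0$, $N\mathbf D_Ie_0=-K_{IJ}e_J$ and $\Gamma$. It follows that
\[
-N\g(\mathbf D_{\tilde e_I}\tilde e_0,\tilde e_J)=K_{IJ}+O(e^{-2\nu\tau}),\qquad
N\g(\mathbf D_{\tilde e_0}\tilde e_I,\tilde e_J)=O(e^{-2\nu\tau}),
\]
because each error contains at least two of the factors $E,w,\beta,\p\beta,\p_\tau\beta$.
Hence $\tilde e_I$ differs from a parallel frame by a rotation
$\mathrm{Id}+O(e^{-2\nu\tau})$. In that frame the level sets of $t$ have
$tk=P+O(e^{-2\nu\tau})$.

The gradient lines of $t$ solve
\begin{equation}\label{e:flow}
dx^i/d\tau=(1+|\beta|^2)^{-1/2}\beta_IE_I^i=O(e^{-2\nu\tau}).
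\end{equation}
We label them by their limits $y=x+O(e^{-2\nu\tau})$. Since $\p_\tau\log N=-h$,
\[
N=N_\infty(y)e^{-h_\infty(y)\tau}\big(1+O(e^{-2\nu\tau})\big),\qquad
t=\frac N{h_\infty}\big(1+O(e^{-2\nu\tau})\big),
\]
with $N_\infty$ smooth and positive. Passing to the coordinates $(t,y)$ therefore costs
only powers of $\tau$. We obtain a Kasner-like patch of any order less than
$2\nu/\sup h_\infty$, and \eqref{e:kre} holds. The closeness of the exponents follows
from \eqref{e:low}.

Suppose finally that $\Sigma$ is closed and \eqref{e:hyp} holds everywhere. Finitely many
charts give the solution on $[0,\infty)\times\Sigma$. No causal curve leaves this region
within $\M$, so it is the whole future of $\Sigma$. The function $t$ and the flow
\eqref{e:flow} are globally defined for $\tau\geq\tau_0$. For small $T$, the set
$\{t<T\}$ is then the required patch. This proves Theorem \ref{t:form}.\qed

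\subsection{The expansion of the metric.}

\begin{lemma}\label{l:exp}
In the patch just constructed, consider a point of a meridian surface where $p_1>p_2$.
Near it there are coordinates $y^1,y^2$ on the surface, smooth positive functions
$a_1,a_2$, a parallel frame diagonalizing $P$, and $\sigma'>0$ such that
\[
e_Ay^B=a_B^{-1}t^{-p_B}\big(\delta_{AB}+O(t^{\sigma'})\big),\qquad
|Z|=a_3t^{p_\phi}\big(1+O(t^{\sigma'})\big).
\]
Here $a_3$ is a smooth positive multiple of the initial value of $|Z|$. Consequently
\begin{equation}\label{e:exp}
g_t=\sum_{A,B=1}^2\big(\delta_{AB}+O(t^{\sigma'})\big)a_Aa_Bt^{p_A+p_B}dy^Ady^B
+\big(1+O(t^{\sigma'})\big)a_3^2t^{2p_\phi}d\phi^2 .
\end{equation}
\end{lemma}

\begin{proof}
After a $\tau$-independent rotation, $E_1,E_2$ are tangent to the surface and
$Q_{AB}=q_A\delta_{AB}+O(e^{-2\nu\tau})$, where $q_A=h_\infty(1-p_A)$. Let
$0<\nu'<\min\{2\nu,q_2-q_1\}$. The equation $\p_\tau E=-QE$ has a fundamental matrix
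$(\mathrm{Id}+S)\,\mathrm{diag}(e^{-q_B\tau})$ with $S=O(e^{-\nu'\tau})$. Indeed, this
requires
\[
\p_\tau S_{AB}=(q_B-q_A)S_{AB}+\big(O(e^{-2\nu\tau})(\mathrm{Id}+S)\big)_{AB}.
\]
As in Levinson's theorem, one solves this by successive approximations, integrating
$S_{21}$ forwards from a large time and the other entries backwards from infinity. So
there are independent smooth vector fields $Y_1,Y_2$ with
$E_A=\sum_B(\delta_{AB}+S_{AB})e^{-q_B\tau}Y_B$. In particular
\begin{equation}\label{e:Y}
Y_1=\lim e^{q_1\tau}E_1,\qquad Y_1\wedge Y_2=\lim e^{(q_1+q_2)\tau}E_1\wedge E_2 .
\end{equation}

Choose coordinates with $Y_1x^2=0$, $Y_1x^1>0$ and $Y_2x^2>0$. Then, with no sum over $B$,
\[
E_Ax^B=e^{-q_B\tau}\big(\delta_{AB}Y_Bx^B+O(e^{-\nu'\tau})\big).
\]
By \eqref{e:flow}, $y^B-x^B$ and its $\tau$-derivative are $O(e^{-(q_B+\nu)\tau})$. Hence
$N\tilde e_Ay^B=E_Ax^B+O(e^{-(q_B+2\nu)\tau})$. This is the first formula, with
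\begin{equation}\label{e:aB}
a_B=N_\infty(h_\infty/N_\infty)^{p_B}/Y_Bx^B
\end{equation}
and any $\sigma'<\nu'/\sup h_\infty$. The second follows by integrating
$\p_\tau\log|Z|=-(h-K_{11}-K_{22})$. The right side is smooth up to the axis, and the
flow \eqref{e:flow} preserves the axis.
\end{proof}

The direction of $Y_1$, which is that of $\p/\p y^1$, is intrinsic: it is the meridian
direction that shrinks fastest. The limits \eqref{e:Y} and $N_\infty$ are obtained from
linear equations with the integrable error $K-K_\infty$. They therefore inherit the
continuity stated in Remark \ref{r:cont}.

\subsection{Proof of Theorem \ref{t:schw}.}

Choose a constant initial lapse. In Schwarzschild, $d\tau$ is then proportional to
$-dr/(r(2M-r))$, so $\tau\in[0,\infty)$ covers $0<r\le r_0$. Normalize the constant so
that $h_\infty=1$. Cover $\Sp^2\times\R$ by $z$-translates of finitely many charts with
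local frames. In them the Schwarzschild values of $E$ and $w$ tend to zero, and $K$ tends
to a matrix with eigenvalues $(-\frac13,\frac23,\frac23)$.

The perturbed variables $(E,K,w)$ start close to the Schwarzschild ones in
$H^5_{\rm ul}$. By Cauchy stability for \eqref{e:sys}, they remain close up to any fixed
time $\tau_1$. By \eqref{e:schwL}, we can apply Proposition \ref{p:main} from a large
$\tau_1$, in case (A), with $A_0$ near $1$ and with $\mu,\nu$ near $\frac13$. The value
$m=5$ is admissible because $5>\frac32+3$. The constants are uniform over the charts.
The arguments of Sections \ref{s:exist} and \ref{s:time} therefore give a Kasner-like
singularity. Since $q_2-q_1$ is near $1$, its order and the exponent $\sigma'$ can both
be taken to be $\frac23-\eta$.

Now let the perturbation tend to zero. By \eqref{e:low} and Cauchy stability, $K_\infty$
and $e^{c\tau/2}(K-K_\infty)$ converge uniformly to their Schwarzschild values. Hence so
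do the exponents, $N_\infty$, $a_3/\sin\theta$ and the limits \eqref{e:Y}. In particular
$Y_1$ is transverse to the lines $\theta=\mathrm{const}$. In Lemma \ref{l:exp} we may
thus take $x^1=\theta$, and let $x^2$ solve $Y_1x^2=0$ with $x^2=z$ at $\theta=0$. By
\eqref{e:aB}, the forms $\omega^B=a_Bdy^B$ depend continuously, pointwise, on the
quantities just listed.\qed

\section{The necessity of the condition $p_\phi\neq0$.}

\subsection{Late slices and the rate of convergence.}

\begin{lemma}\label{l:late}
Consider a point with $p_\phi\neq0$ in any Kasner-like patch. Near it, the slices
$\{t=\mathrm{const}\}$ satisfy \eqref{e:hyp} for some $\delta>0$ and any given $s,\e$,
once $t$ is small.
\end{lemma}

\begin{proof}
Put $\tau=-\log t$, so that $N=t$ and $K=tk$. The identities \eqref{e:kin} hold with
$Q=\mathrm{Id}-K$, and Lemma \ref{l:refl} holds too. On the axis $p_\phi$ is a double
exponent, so it equals $\frac23$, and we use case (A). Off the axis we use case (B). In
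both cases $Q|_{\mathcal V}$ has a positive lower bound at late times, by \eqref{e:alg}.

The first inequality in \eqref{e:ode}, with \eqref{e:R}, shows that $E$ and $\Gamma$ decay
exponentially. All derivatives of $K$ are bounded. So by \eqref{e:kin}, all derivatives
of $E$ and $\Gamma$ grow at most like $e^{A\tau}$, with $A$ independent of the order. By
interpolation they decay too. The components of $t^{j+2}\nabla^j\Rm$ and
$t^{j+2}\nabla^{j+1}k$ are polynomials in derivatives of $K,E,\Gamma$, and each term has a
factor coming from $E$ or $\Gamma$. They therefore tend to zero, while $tH\to1$. Finally,
a ball of radius $O(t)$ has coordinate size $O(|E|)$ modulo rotations.
\end{proof}

Since $t$ is intrinsic, Lemma \ref{l:exp} now applies in every patch, wherever
$p_\phi\ne0$ and $p_1>p_2$.

\begin{lemma}\label{l:rate}
In a patch of order $\sigma$, consider a point off the axis with $p_\phi\neq0$ and
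$p_1>p_2$. If $Y_1p_\phi\neq0$ there, then $\sigma<2(1-p_1)$.
\end{lemma}

\begin{proof}
We compute the scalar curvature $R$ of \eqref{e:exp}. Use the coordinates
$t^{p_A-1}y^A$ and $t^{p_\phi-1}\phi$, with the exponents frozen at the given point. In
them $t^{-2}g_t$ is bounded and non-degenerate, and each derivative in direction $A$
contributes a factor $O(t^{1-p_A}|\log t|)$. Terms with a derivative in direction $2$, or
with a remainder $O(t^{\sigma'})$, contribute $o(t^{2-2p_1})$ to $t^2R$.

A metric $\sum e^{2f_i}(dy^i)^2$ that depends only on $y^1$ has
\[
R=-2e^{-2f_1}\big(f_2''+f_3''+f_2'^2+f_3'^2+f_2'f_3'-f_1'(f_2'+f_3')\big).
\]
Insert $f_i=p_i\log t+\log a_i$, with $p_3=p_\phi$, and use $p_1'+p_2'+p_\phi'=0$. This
gives
\[
t^2R=-2a_1^{-2}\,t^{2-2p_1}(\log t)^2
\big(p_1'^2+p_2'^2+p_2'p_\phi'+p_\phi'^2+o(1)\big).
\]
The bracket has a positive limit if $p_\phi'\neq0$. On the other hand, the Hamiltonian
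constraint gives $t^2R=|tk|^2-(\tr tk)^2=O(t^\sigma)$.
\end{proof}

\subsection{Perturbing the exponents.}

From now on $\Sigma$ is closed. Let $\Phi$ be the constraint map. We recall the following
facts about its linearization at a solution; see \cite{Mo,FMM}.

The elements of $\ker D\Phi^*$, called KIDs, correspond to the Killing fields of the
development. On a connected open set they are smooth, they form a space of dimension at
most $10$, and they are determined by their values on any open subset. On a closed
manifold, the range of $D\Phi:H^l\times H^{l-1}\to H^{l-2}$ is the $L^2$-orthogonal
complement of the KIDs, and smooth elements are dense in its kernel. If $D\Phi$ is onto,
the implicit function theorem shows that each smooth element of the kernel is tangent to
a smooth curve of smooth solutions. By averaging over $O(2)$, the last statement holds
within $\X$ whenever there is no non-zero \emph{invariant} KID. Note that $Z$ is not
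invariant, since reflections reverse it.

\begin{lemma}\label{l:kid}
Every $\dd\in\KK$ is a limit of data in $\X$ without non-zero invariant KIDs.
\end{lemma}

The proof is in Appendix \ref{a:kid}. For $0<\sigma\le\frac12$, let $\G_\sigma$ be the
interior of the set of data in $\X$ whose development contains a patch with a point off
the axis at which
\[
0<1-p_1<\sigma/2,\qquad Y_1p_\phi\neq0 .
\]
At such a point $p_1>\frac34>p_2$ and $p_\phi\neq0$. Lemma \ref{l:rate} gives
\begin{equation}\label{e:disj}
\G_\sigma\cap\KK_\sigma=\emptyset .
\end{equation}

\begin{proposition}\label{p:dense}
If $\dd\in\KK$ and $p_\phi$ vanishes somewhere but not identically, then
$\dd\in\overline{\G_\sigma}$ for every $\sigma\in(0,\frac12]$.
\end{proposition}

\begin{proof}
By \eqref{e:alg} and connectedness, the open set $\{0<1-p_1<\sigma/2\}$ of the singularity
is non-empty. Pick a point $y_0$ in it on a free $SO(2)$-orbit, and let
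$P_0=\mathrm{diag}(p_1,p_2,p_\phi)(y_0)$.

\emph{Step 1: A functional near Kasner.} Let $\mathring\dd$ be the Kasner data with the
Euclidean metric in coordinates $(\xi^1,\xi^2,\xi^3)$ and with $k=P_0/\epsilon_0$. We
consider tensors that are independent of $\xi^3$ and invariant under
$\xi^3\mapsto-\xi^3$, over the disc $B_4\subset\R^2$. To such a pair $\dd'$ near
$\mathring\dd$ we assign initial values $\mathcal U(\dd')=(E,K,w)$, using $N=\epsilon_0$
and the Gram--Schmidt frame. For $\mathring\dd$ these are $(\epsilon_0\p_A,P_0,0)$. Fix
$\epsilon_0$ so small that Proposition \ref{p:main} applies near these values, in case (B),
for both $n=2$ and $n=3$.

For reflection invariant initial values $\mathcal U$ near $\mathcal U(\mathring\dd)$,
define a function on $B_1$ by
\[
F(\mathcal U)=\frac{Y_1p_\phi}{Y_1\xi^1},\qquad p_\phi=(K_\infty)_{33}/h_\infty .
\]
By Remark \ref{r:cont} and \eqref{e:Y}, this makes sense without the constraints, and $F$
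is continuous. Put
\[
\ell_{\dd'}(v)=\p_\lambda\big|_{\lambda=0}
F\big(\mathcal U(\dd')+\lambda\,D\mathcal U(\dd')v\big).
\]
Treat a multiple of $\lambda$ as a third coordinate in Proposition \ref{p:main} and Remark
\ref{r:cont}. This shows that the derivative exists, and that it is continuous in
$(\dd',v)$ in a Sobolev norm of some finite order $l$. It also shows that for any smooth
curve $\dd_\lambda$ through $\dd'$ with tangent $v$, the limits that define $F$ may be
differentiated in $\lambda$. At finite $\tau$ the derivative solves the linearized system,
which sees only $v$. Hence
$\p_\lambda|_{\lambda=0}F(\mathcal U(\dd_\lambda))=\ell_{\dd'}(v)$.

\emph{Step 2: Variations of Kasner.} For a function $f(\xi^1)$, define $v_f$ by
\[
\delta g=2f\big((d\xi^2)^2-(d\xi^3)^2\big),\qquad
\delta K=f\,\mathrm{diag}(p_2-p_\phi,\ p_\phi-p_1,\ p_1-p_2),
\]
where $K=\epsilon_0k$ is viewed as an endomorphism. The linearized Hamiltonian constraint
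holds because $\delta R=\tr\delta K=\tr(P_0\delta K)=0$. The linearized momentum
constraint is $(\delta K_{22}+\delta K_{33})'=(p_\phi-p_2)f'$, which also holds.

Let $f$ be a polynomial of degree $i\ge1$. The linearization of \eqref{e:sys} at Kasner is
\[
\p_\tau\delta K=\mathcal A_IE_I\delta w,\qquad
\p_\tau\delta w=\mathcal A_I^TE_I\delta K+L(P_0)\delta w,
\]
with coefficients independent of $\xi$. Initially $\delta w$ is a multiple of $f'$. So the
solution is polynomial in $\xi^1$, the degree of $\delta w$ is at most $i-1$, and the
leading coefficient of $\delta K$ is constant in time. Thus $\delta p_\phi$ has degree
exactly $i$, since $p_1\ne p_2$. As $p_\phi$ is constant for $\mathring\dd$,
\begin{equation}\label{e:nz}
\ell_{\mathring\dd}(v_f)=\p_1\delta p_\phi\not\equiv0 .
\end{equation}
Let $\mathcal P$ be the $11$-dimensional space spanned by $\xi^1,\dots,(\xi^1)^{11}$.

\emph{Step 3: Blow-up.} Centre the coordinates of Lemma \ref{l:exp} at $y_0$ and set
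\[
\xi^A=\epsilon_0a_At^{p_A-1}y^A,\qquad \xi^3=\epsilon_0a_3t^{p_\phi-1}\phi,
\]
with coefficients and exponents evaluated at $y_0$. For small $t$ the set
$B_4\times\Sp^1$ is an embedded solid torus. On it, the data of the slice $t$, with lengths
multiplied by $\epsilon_0/t$, converge smoothly to $\mathring\dd$ as $t\to0$. The period
of $\xi^3$ plays no role.

Take $t_j\to0$. By Lemma \ref{l:kid} and Cauchy stability, we can perturb the rescaled data
on the slice $t_j$ to data $\dd_j\in\X$ without non-zero invariant KIDs. We make the
perturbations so small that $\dd_j\to\mathring\dd$ over $B_4$, and that the developments
of $\dd_j$, scaled back, contain Cauchy data converging to $\dd$.

\emph{Step 4: Local variations.} The operator $D\Phi(\mathring\dd)$ is onto between the
Sobolev spaces of invariant tensors over $B_4$. To see this, extend a source to a large
flat three-torus, change it away from $B_4\times\Sp^1$ to make it orthogonal to the KIDs,
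solve, and average. The kernel of a surjective operator varies continuously with the
operator. Hence there are linear maps $\mathcal P\ni f\mapsto v_f^j\in\ker D\Phi(\dd_j)$,
defined over $B_4$, with $v_f^j\to v_f$ in $H^l\times H^{l-1}$.

Let $\chi\in C_c^\infty(B_4)$ equal $1$ on $B_3$, and let
$\mathcal T=\overline B_2\times\Sp^1$. The set $\Sigma\setminus\mathcal T$ is connected, so
it carries at most $10$ independent KIDs of $\dd_j$. We can therefore choose
$f_j\in\mathcal P$ of norm $1$ such that $D\Phi(\dd_j)(\chi v^j_{f_j})$ is orthogonal to all
of them. After passing to a subsequence, $f_j\to f\neq0$.

\emph{Step 5: Global variations.} We claim that on $\mathcal T$, the variation
$v=v_{f_j}^j$ is a limit in $H^l\times H^{l-1}$ of global solutions of the linearized
constraints at $\dd_j$. Let $\psi$ be a continuous functional on
$(H^l\times H^{l-1})(\mathcal T)$ that annihilates all global solutions. By the closed
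range theorem, $\psi=D\Phi^*X$ on $\Sigma$ for some $X\in H^{2-l}$. Outside $\mathcal T$
this says that $X$ is a KID. The tensor $D\Phi(\chi v)$ is supported there, so
\[
\psi(v)=\langle X,D\Phi(\chi v)\rangle=0 .
\]
The Hahn--Banach theorem proves the claim. By density and averaging, the global solutions
may be taken smooth and invariant.

By \eqref{e:nz} and continuity, for large $j$ one of these solutions $\tilde v$ has
$\ell_{\dd_j}(\tilde v)\not\equiv0$. It is tangent to a curve $\dd_{j,\lambda}$ in $\X$.
So $F(\mathcal U(\dd_{j,\lambda}))\not\equiv0$ on $B_{1/4}$ for all small $\lambda\neq0$;
here we use that the polynomial \eqref{e:nz} is non-zero on every disc. This property is
open in $\X$.

Section \ref{s:geo} provides a patch over $B_{1/4}$, whose exponents are close to $P_0$.
Hence the data $\dd_{j,\lambda}$, scaled and evolved back to the original hypersurface,
lie in $\G_\sigma$. They approach $\dd$ if $j\to\infty$ and $\lambda\to0$ fast enough.
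\end{proof}

\subsection{Proof of Theorem \ref{t:iff}.}

Suppose that $p_\phi$ has no zeros. By Lemma \ref{l:late} and compactness, a late slice
satisfies \eqref{e:hyp} at every point, with room to spare. By Cauchy stability the same
is true for nearby data. Theorem \ref{t:form} then shows that $\dd$ is stable.

Suppose that $p_\phi$ vanishes somewhere, but not identically. By Proposition
\ref{p:dense} and \eqref{e:disj}, $\dd$ is not interior to any $\KK_\sigma$. This proves
(a). Moreover $\dd\in\KK_{1/j}$ for some integer $j\ge2$, so $\dd$ lies on the boundary of
the open set $\G_{1/j}$. These boundaries are nowhere dense, which proves (b).

Suppose that $p_\phi$ takes both signs. By Lemma \ref{l:late} and Theorem \ref{t:form},
every nearby development contains a patch with $p_\phi>0$ and a patch with $p_\phi<0$. A
nearby datum in $\KK$ therefore belongs to the meagre set in (b). The examples in Appendix
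\ref{a:ex} complete the proof of (c).\qed

\appendix

\section{Proof of Lemma \ref{l:kid}.}\label{a:kid}

For results of this type without symmetry, see \cite{BCS}. The slices
$\{t=\mathrm{const}\}$ have mean curvature $(1+o(1))/t$, so two of them serve as barriers
for any large constant. By Gerhardt's theorem \cite{G}, a Cauchy hypersurface with that
constant mean curvature $H>0$ lies between them. It is unique by the maximum principle,
hence invariant. By Cauchy stability it suffices to perturb its data $(g,k)$.

Let $\hat k$ be the trace-free part of $k$, and let $\pi$ be a small invariant transverse
traceless tensor. The conformal method gives polarized data
\[
\big(\psi^4g,\ \psi^{-2}(\hat k+\pi)+\tfrac13H\psi^4g\big),
\]
with $\psi\to1$ as $\pi\to0$. Indeed, the linearized Lichnerowicz operator at $\psi=1$ is
$8(-\Delta+|k|^2)$, which is invertible.

The normal component $f$ of a KID of constant mean curvature data solves
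$\Delta f=|k|^2f$, so it vanishes. An invariant KID of the new data is thus an element $X$
of the finite-dimensional space $\mathfrak c$ of invariant conformal Killing fields of $g$.
It satisfies
\begin{equation}\label{e:ck}
\mathcal L'_X(\hat k+\pi)=0,\qquad \mathcal L'_X=\mathcal L_X+\tfrac13\operatorname{div}X .
\end{equation}

For $X\neq0$ in $\mathfrak c$, the operator $\mathcal L'_X$ has infinite rank on invariant
transverse traceless tensors. To see this, note that $X\perp Z$ by reflection invariance.
So on some thin invariant solid torus there is an invariant function $S$ with $XS\neq0$.
Let $e$ be a unit field orthogonal to $\zeta$ and $\nabla S$, and let $\chi$ be an
invariant cut-off. The trace-free tensors
\[
\chi\cos(\omega S)\,(e\otimes e-\zeta\otimes\zeta)
\]
have divergence bounded in $L^2$ as $\omega\to\infty$. Their transverse traceless parts
$\pi_\omega$ therefore differ from them by $O(1)$ in $H^1$. Hence
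$\omega^{-1}\mathcal L'_X\pi_\omega$ tends to zero weakly in $L^2$ but not strongly, which
is impossible in a finite-dimensional space.

By compactness of the unit sphere of $\mathfrak c$, there is a finite-dimensional space of
tensors $\pi$ on which every $\mathcal L'_X$ with $|X|=1$ has rank at least
$\dim\mathfrak c$. In that space, the solutions of \eqref{e:ck} for a fixed $X$ have
codimension at least $\dim\mathfrak c$. The sphere has dimension $\dim\mathfrak c-1$. So
the tensors $\pi$ that satisfy \eqref{e:ck} for some $X\ne0$ form a semi-algebraic set of
positive codimension. We choose a small $\pi$ outside it.\qed

\section{Examples far from Schwarzschild.}\label{a:ex}

The following are polarized Gowdy space-times; compare \cite{IM90}. On
$\Sp^2\times\Sp^1_z$, with $r=1-\cos\alpha$, consider
\[
\g=r^2e^{2\Omega}(-d\alpha^2+d\theta^2)+e^{2\psi}r^2\sin^2\theta\,d\phi^2
+e^{-2\psi}\big(\tfrac2r-1\big)dz^2 .
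\]
For $\psi=\Omega=0$ this is Schwarzschild with $M=1$. Put $\varrho=\sin\alpha\sin\theta$,
$\p_\pm=\p_\alpha\pm\p_\theta$ and $W=\frac14\log(\g_{\phi\phi}/\g_{zz})=W_S+\psi$. The
vacuum equations reduce to
\[
\p_\alpha(\sin\alpha\,\p_\alpha\psi)=\sin\alpha\,\Delta_{\Sp^2}\psi,\qquad
\p_\pm\Omega=\frac{\varrho}{\p_\pm\varrho}\big((\p_\pm W)^2-(\p_\pm W_S)^2\big).
\]
The first equation is the integrability condition for the other two.

At a small $\alpha_0$ prescribe $\psi=0$ and $\sin\alpha_0\,\p_\alpha\psi=v_0(\theta)$.
Take $v_0$ supported in $(\frac\pi3,\frac{2\pi}3)$ and symmetric about the equator. For
$0<\alpha\le\alpha_0$, the function $\psi$ is supported in $(\frac\pi4,\frac{3\pi}4)$,
where $\p_\pm\varrho=\sin(\theta\pm\alpha)\neq0$. By the equatorial symmetry we can take
$\Omega=0$ near both poles.

The energy $\sin^2\alpha\,(\|\p_\alpha\psi\|_{L^2}^2+\|\nabla\psi\|_{L^2}^2)$ on $\Sp^2$
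decreases as $\alpha$ decreases, and the equation commutes with $\Delta_{\Sp^2}$. Hence
$\sin\alpha\,\p_\alpha\psi$ is bounded in every $C^j$. Integrating the equation shows that
it converges smoothly as $\alpha\to0$, to a limit $v=v_0+O(\alpha_0^2)$.

Use the time $\tau=-\log\alpha$. On the support of $\psi$ we have
$E_\theta=\alpha\p_\theta$ and $\Gamma,a=O(\alpha|\log\alpha|)$. In the directions
$(\theta,z,\phi)$,
\[
K\to\mathrm{diag}\big((1+v)(2+v),\ -1-v,\ 2+v\big),\qquad h\to v^2+3v+3>0 .
\]
Elsewhere the metric is Schwarzschild. So late slices satisfy the derivative bounds in
\eqref{e:hyp} at every point.

The last two entries of the limit never vanish together. Hence at each point Theorem
\ref{t:form} applies, either to the action on $\phi$ or to the polarized action
$z\mapsto z_0\pm z$. The harmonic gauge and the function $t$ do not depend on which action
is used, so the patches fit together as in Section \ref{s:time}. The solution belongs to
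$\KK$, and
\[
p_\phi=\frac{2+v}{v^2+3v+3}.
\]
If $\min v>-2$, the singularity is stable under all polarized axi-symmetric
perturbations, however large $v$ is. If $\min v<-2$, then $p_\phi$ changes sign, and we
obtain the examples in Theorem \ref{t:iff}(c).

\end{document}
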